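\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\allowdisplaybreaks

\begin{document}

\title[Localization of the vertex reinforced random walk]{The vertex reinforced random walk localizes on every graph of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Reinforced random walk, localization, random walk on graphs, time reversal}
\subjclass[2010]{60K35, 60K37, 60G50}

\begin{abstract}
We prove that the linearly vertex reinforced random walk on an arbitrary graph of bounded degree almost surely visits finitely many vertices, as conjectured by Volkov. Moreover, the number of visited vertices has a stretched exponential tail, uniformly over all graphs with a given maximal degree. Our strategy is to compare the walk with its time reversal. A Radon--Nikodym derivative shows that the local clocks of the walk are synchronized, and a monotone quadratic form shows that synchronized trajectories end in a set of small volume. The \L ojasiewicz inequality then confines the walk.
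\end{abstract}

\maketitle

\section{Introduction}

\subsubsection*{Description of the model.}
Let $G=(V,E)$ be a connected graph without loops or parallel edges. Fix a vertex $o$ and initial weights $a_x>0$, $x\in V$. The \emph{Vertex Reinforced Random Walk} (VRRW) $(X_n)_{n\geq0}$ starts at $X_0=o$ and follows two rules:
\begin{itemize}
\item At time $n$ the vertex $x$ has weight $Z_n(x)=a_x+|\{1\leq k\leq n:X_k=x\}|$.
\item Given the past, $X_{n+1}$ is a neighbour $v$ of $X_n$, chosen with probability proportional to $Z_n(v)$.
\end{itemize}
In the classical model all initial weights equal one, except that $a_o=2$ if the visit at time $0$ is counted. We write $\mc R=\{X_n:n\geq0\}$ for the range.
\begin{center}
\textit{Question:} On which graphs is $\mc R$ finite with probability one?
\end{center}
Volkov~\cite{V} conjectured that bounded degree is sufficient. We prove this conjecture in a quantitative form.

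\begin{theorem}\label{thm:main}
Let $\Delta\geq2$ and $0<a_-\leq a_+<\infty$. There are $c,C>0$, depending only on $\Delta$ and $a_\pm$, with the following property. For every connected graph with degrees at most $\Delta$, every starting point and all initial weights in $[a_-,a_+]$,
\[
\bb P(|\mc R|\geq n)\leq C\exp(-n^{c})\qquad\text{for all }n\geq1.
\]
In particular, the VRRW on any graph of bounded degree has finite range almost surely.
\end{theorem}

No assumption is made on the cycles, the cliques or the volume growth of $G$. The theorem covers, for instance, the triangular lattice and every Cayley graph of a finitely generated group.

\begin{remark}\rm
On an infinite graph the exponent $c$ cannot exceed one, since following a geodesic for $n$ steps has probability at least $e^{-Cn}$. Some assumption on the degrees is also needed. On the tree whose vertices at depth $k$ have $(k+2)^2$ children, the classical walk moves away from the root at every step with positive probability.
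\end{remark}

\subsubsection*{Literature on the vertex reinforced random walk.}
The model is due to Pemantle~\cite{P}. He and Bena\"im~\cite{B} related it, on finite graphs, to the replicator equation. On $\bb Z$, Pemantle and Volkov~\cite{PV} proved that the range is finite, and Tarr\`es~\cite{T04} proved that exactly five vertices are visited infinitely often. Volkov~\cite{V} showed that on every graph of bounded degree the range is finite with \emph{positive} probability, and he proved his conjecture for trees. Bena\"im and Tarr\`es~\cite{BT} extended the positive probability statement to many symmetric interactions. Almost sure results on complete-like finite graphs are in~\cite{LV,QT}. For the linear model on infinite graphs, the published almost sure localization results known to us concern $\bb Z$ and trees.

\subsubsection*{Comparison with strongly reinforced walks.}
Under superlinear reinforcement, almost sure localization is much better understood. Cotar and Thacker~\cite{CT} obtain it for edge and vertex reinforced walks from upper bounds on the law of the local times. Erhard and Reis~\cite{ER} obtain it for the Ant random walk, in which two reinforcements compete, by bounding a Radon--Nikodym derivative with respect to a system of urns. Their argument uses that one of the reinforcements dominates.

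There is no such domination in the linear model. Heavy regions compete with each other, and vertices on the boundary of a trap are visited infinitely often. Triangles add a further obstacle: a common neighbour of the endpoints of a heavy edge grows faster than they do, so the heavy region can migrate from clique to clique. We keep from~\cite{ER} the idea of estimating a Radon--Nikodym derivative on a selected set of trajectories. Our reference model, however, is the time reversal of the walk.

\subsubsection*{Main ideas of the proof.}
Suppose that the walk has discovered $K$ vertices, with $K$ large. Each entrance into unexplored territory gives it a chance to be trapped, unless it enters next to a heavy vertex. Hence a positive fraction of the $K$ vertices must be heavy.

To exploit this we use a continuous time construction with weights $z_x$, and attach to each vertex a clock that runs at speed $1/z_x$ while the walk is there. The reversed process gives two estimates. First, the expected clock time spent in a set of weight configurations is essentially bounded by the Lebesgue measure of that set in logarithmic coordinates. This is in the spirit of~\cite{CT}. Second, the clocks of neighbouring heavy vertices nearly agree. Here we use a variant of a martingale of Sabot and Tarr\`es~\cite{ST}.

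When each vertex is read according to its own clock, the weights therefore almost solve $\dot z_x=z_x\sum_{v\sim x}z_v$. This holds whatever the order in which the walk visited the different regions. Along pairs of solutions an indefinite quadratic form is monotone, a mechanism familiar from hyperbolic dynamics~\cite{W}. We deduce that approximate solutions end in a set of exponentially small volume, so the total remaining clock time is exponentially small.

Finally we pass to similarity variables, as in the study of blow-up for semilinear heat equations~\cite{GK}. The weights then form an approximate gradient flow of bounded mass. By the \L ojasiewicz inequality this flow has bounded length, and so it reaches only a bounded number of new vertices.

\subsection{Structure of the paper}
\begin{itemize}
\item Section~\ref{sec:prelim} contains notation, the continuous time construction and the two results that we quote.
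\item In Section~\ref{sec:clock} we define the clocks, state four lemmas and deduce Theorem~\ref{thm:main}.
\item In Section~\ref{sec:proofs} we prove the three lemmas that concern the walk.
\item Appendix~\ref{sec:length} contains the proof of the fourth lemma, on gradient flows.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Graphs and constants}
From now on $G$ is as in Theorem~\ref{thm:main} and has at least two vertices. We write $B(v,r)$ for closed balls and $\partial S$ for the outer vertex boundary of $S$. The adjacency matrix is $A$, so $(Ap)_x=\sum_{v\sim x}p_v$. On $\bb R^F$, with $F\subset V$ finite, $A$ denotes the adjacency matrix of the induced graph. At most $\Delta^{2K}$ connected sets of $K$ vertices contain $o$.

Positive constants $c,C$ may change from line to line and depend only on $\Delta$ and $a_\pm$. ``Large'' means larger than such a constant. Products and functions of vectors are taken coordinatewise, and $p\cdot q$ is the scalar product.

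\subsection{Volumes}\label{sec:vol}
If $|F|=K$ we put $\langle\xi,\xi'\rangle=K^{-1}\xi\cdot\xi'$ and $\|\xi\|^2=\langle\xi,\xi\rangle$ on $\bb R^F$. In a subspace of dimension $n\leq K$, a $\|\cdot\|$-ball of radius $r$ has Lebesgue measure between $r^n$ and $C^Kr^n$. Hence a set of diameter at most $Cr$ meets at most $C^K$ cubes of the grid of mesh $r$. For $m\geq1$, the set $\{\sum_x|\xi_x|\leq Km\}$ meets at most $(Cm)^K$ unit cubes of the grid.

\subsection{Continuous time construction}\label{sec:cont}
The following version of Rubin's construction is known, see~\cite{T11,QT}. Let $W_x$, $x\in V$, be independent Gamma variables of shape $a_x$ and rate one, and let $w_x=\log W_x$. Given $W$, consider a jump process $X(t)$ with $X(0)=o$, and set
\[
T_x(t)=\int_0^t\one_{\{X(r)=x\}}dr,\qquad u(t)=w+AT(t),\qquad z(t)=e^{u(t)}.
\]
The process jumps to a neighbour $v$ of its position at rate $z_v(t)$. It is defined up to the limit $\zeta\leq\infty$ of its jump times. Each $z_x$ is nondecreasing, and is constant while the walk is at $x$.

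The \emph{history} at time $t$ consists of the successive positions $x_0=o,\dots,x_n$ and the sojourn lengths $r_0,\dots,r_n$, whose sum is $t$. Let $\mathsf z_k$ be the value of $z_{x_k}$ during the $k$-th sojourn. Given $W$, the history has density
\begin{equation}\label{eq:density}
\mathsf z_1\cdots\mathsf z_n\,\exp\Big(-\sum_x(z_x(t)-W_x)\Big).
\end{equation}
So, given the history, $W_v$ is Gamma with shape $Z_n(v)$ and rate $e^{(AT(t))_v}$, and $z_v(t)$ has conditional mean $Z_n(v)$. Therefore the jump chain of $X(\cdot)$ is the VRRW.

\subsection{Two known results}
The first result is due to Volkov~\cite{V}. In this form it is a case of~\cite[Theorem~4]{BT}.

\begin{theorem}\label{thm:trap}
Let $H$ be a finite connected graph, and let $S\subset H$ induce a complete $k$-partite graph with parts $V_1,\dots,V_k$, where $k\geq2$. Assume that for every $x\in\partial S$ there is an $i$ such that $x$ has no neighbour in $V_i$ and is not adjacent to all of $S\setminus V_i$. Then, with positive probability, the set of vertices that the VRRW on $H$ visits infinitely often is $S\cup\partial S$.
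\end{theorem}

The initial weights play no role here, since Gamma laws of different shapes are equivalent. The second result is the gradient inequality of \L ojasiewicz~\cite{L}.

\begin{theorem}\label{thm:loj}
Let $P$ be a real polynomial on $\bb R^n$ and $q\in\bb R^n$. There are $\alpha\in(0,1/2]$ and $C'<\infty$ such that $|P-P(q)|^{1-\alpha}\leq C'|\nabla P|$ in a neighbourhood of $q$.
\end{theorem}

\section{The clocks of the walk}\label{sec:clock}

\subsubsection*{Regular times.}
A vertex is \emph{discovered} once it or one of its neighbours has been visited. Let $F(t)$ be the set of vertices discovered by time $t$, and let $K(t)=|F(t)|$. Let $I_x$ and $O_x$ count the jumps into and out of $x$. Given $W$, their compensators are $z_x-W_x$ and
\[
\Lambda_x(t)=\int_0^tN_x\,dT_x,\qquad\text{where }N=Az .
\]
Put $\gamma=1/(4800\Delta)$. The constants $c_0,C_0$ below are fixed by Lemma~\ref{lem:reg}.

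\begin{definition}
Let $F=F(t)$, $K=K(t)$ and $\lambda=K^\gamma$. The time $t$ is \emph{regular} if:
\begin{enumerate}
\item[(R1)] $|w_x|\leq\lambda$ and $W_x\leq\lambda$ for all $x\in F$, and $\sum_{x\in F}|w_x|\leq C_0K$;
\item[(R2)] on $[0,t]$ and for all $x\in F$, each of $I_x,O_x$ differs from its compensator by at most $\lambda$ plus half the compensator;
\item[(R3)] at least $c_0K$ vertices $x\in F$ satisfy $u_x(t)\geq\frac13\log K$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:reg}
There are $c_0,C_0$ such that, for large $K_0$, with probability at least $1-\exp(-K_0^{\gamma/2})$ every time $t$ with $K(t)\geq K_0$ is regular.
\end{lemma}

For a regular time $t$ let $\nu(s)=|\{x\in F:u_x(t)\geq s\}|$, and define
\[
\psi(t)=\max_{x\in F}u_x(t),\qquad b(t)=\max\{s\,\nu(s):s\geq\tfrac13\log K\}.
\]
By (R3),
\begin{equation}\label{eq:b}
b(t)\geq\psi(t)\geq\tfrac13\log K,\qquad b(t)\geq\tfrac{c_0}3K\log K.
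\end{equation}

\subsubsection*{Reading each vertex on its own clock.}
The \emph{clock time} of a set $\mc I$ of times is
\[
\tau(\mc I)=\int_{\mc I}\frac{dt}{z_{X(t)}(t)}.
\]
Fix a time $t$, called the horizon. For $x\in F(t)$ and $r\leq t$, the remaining clock of $x$ is
\[
\theta_x(r)=\int_r^t\frac{dT_x}{z_x}.
\]
For $\sigma\in\bb R$ we set
\begin{equation}\label{eq:retime}
\widehat T_x(\sigma)=\int_0^t\one_{\{\theta_x>e^{-\sigma}\}}\,dT_x,\qquad U(\sigma)=w+A\widehat T(\sigma).
\end{equation}
If $e^{-\sigma}<\theta_x(0)$, let $y_x(\sigma)=e^{-\sigma}z_x(r)$, where $r$ is the first time with $\theta_x(r)=e^{-\sigma}$. Otherwise let $y_x(\sigma)=0$. Then $\widehat T'=y$ and $U'=Ay$ almost everywhere, and $U(\infty)=u(t)$.

To measure how far the clocks are from each other, let
\[
h_x=\Big(1+\max_{v\in F\cap B(x,1)}z_v(t)\Big)^{-2},\qquad\varphi_x=\sqrt{h_x+\theta_x}.
\]
For an edge $e=\{x,v\}$ inside $F$ define
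\[
\mc S_e=\int_0^tz_xz_v\,(\varphi_x-\varphi_v)^2\,(dT_x+dT_v),\qquad\mc S(t)=\sum_e\mc S_e.
\]

\begin{lemma}\label{lem:sync}
There is a constant $Y\geq1$ with the following property. Let $t$ be regular, let $\sigma$ be large and assume $\lambda\leq e^{\sigma/200}$. Then for every $x\in F$:
\begin{enumerate}
\item[(a)] $y_x(\sigma)\leq Y$, and $\widehat T_x(\sigma)\leq\sigma+C+|w_v|$ for every neighbour $v\in F$ of $x$.
\item[(b)] If $\mc S_e\leq e^{\sigma/8}$ for all edges $e$ at $x$, then $|y_x(\sigma)-e^{U_x(\sigma)-\sigma}|\leq Ce^{-\sigma/16}$.
\end{enumerate}
\end{lemma}

The next lemma is the main estimate of the paper.

\begin{lemma}\label{lem:clock}
There are constants $c_1,C_1,K_1$ such that the following holds. Let $\mc I_k$ be the set of regular times with $K(t)\geq K_1$ and $b(t)\in[k,k+1)$. Let $\mc I_k'$ be the subset on which $\mc S(t)>C_1b(t)^2/K(t)$. Then for all integers $k\geq1$,
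\[
\bb E\,\tau(\mc I_k)\leq e^{-2c_1k},\qquad\bb E\,\tau(\mc I'_k)\leq e^{-3k}.
\]
\end{lemma}

The last lemma is deterministic.

\begin{lemma}\label{lem:length}
For every $m$ there is $C(m,\Delta)<\infty$ with the following property. Let $\sigma_1\geq0$, and let $p:[\sigma_1,\infty)\to[0,\infty)^V$ be Lipschitz and supported in a finite set on each bounded interval. If $\|p\|_1\leq m$ and $\|p'-p(Ap-1)\|_1\leq e^{-\sigma/20}$ almost everywhere, then
\[
\sum_x\sup_{\sigma\geq\sigma_1}p_x(\sigma)\leq C(m,\Delta).
\]
\end{lemma}

We first show how these four lemmas imply the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K_0$ be large and let $t_0$ be the first time with $K(t)\geq K_0$. Let $\Omega_0$ be the event that all times $t\in[t_0,\zeta)$ are regular and that
\begin{equation}\label{eq:good}
\tau(\mc I_k)\leq e^{-c_1k},\qquad\tau(\mc I'_k)\leq e^{-2k}\qquad\text{for all }k\geq K_0.
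\end{equation}
By Lemmas~\ref{lem:reg} and~\ref{lem:clock} and Markov's inequality, $\bb P(\Omega_0^c)\leq C\exp(-K_0^{\gamma/2})$. We show that $K(t)\leq CK_0$ for all $t$ on $\Omega_0$, which proves the theorem. We may assume that $t_0<\zeta$. Note that $b(t)\geq K(t)\geq K_0$ for $t\geq t_0$, by~\eqref{eq:b}.

\textit{First step: good horizons.} Since $b\geq\psi$, \eqref{eq:good} gives
\begin{equation}\label{eq:remain}
\tau([t,\zeta))\leq Ce^{-c_1\psi(t)}\qquad\text{for }t\geq t_0.
\end{equation}
After $t_0$, a newly discovered vertex has $u_x=w_x\leq\log\lambda<\psi$. So $\psi$ is nondecreasing and $1$-Lipschitz on $[t_0,\zeta)$. It tends to infinity. If $K(t)\to\infty$ this follows from~\eqref{eq:b}, and otherwise $\zeta=\infty$ and some $T_x$ diverges.

Let $\psi_0=\psi(t_0)$, which is large, and let $j\geq\psi_0$ be an integer. The times with $\psi\in[j,j+1)$ have clock time at least $e^{-j-1}$. Among them, those with $b\geq 2j/c_1$ or with $\mc S>C_1b^2/K$ have clock time at most $Ce^{-2j}$, by~\eqref{eq:good}. Hence there is a time $t_j\geq t_0$ with
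\begin{equation}\label{eq:tj}
\psi(t_j)\geq j,\qquad K(t_j)\leq b(t_j)\leq Cj,\qquad\mc S(t_j)\leq Cj^2.
\end{equation}

\textit{Second step: the infinite horizon.} Define $\theta^\infty,\widehat T^\infty,U^\infty,y^\infty$ as in~\eqref{eq:retime}, for all $x\in V$ and with horizon $\zeta$. The clocks are finite by~\eqref{eq:remain}. Put $\sigma_1=c_1\psi_0/4$. For $\sigma\geq\sigma_1$ take $j=\lceil4\sigma/c_1\rceil$ and $F_\sigma=F(t_j)$. Then $|F_\sigma|\leq C\sigma$, and $W_x\leq C\sigma$ on $F_\sigma$.

By~\eqref{eq:remain}, $\theta_x^\infty(t_j)\leq e^{-2\sigma}$ for all $x$. So $\widehat T^\infty(\sigma)$ and $y^\infty(\sigma)$ vanish at vertices not visited by time $t_j$. For $x\in F_\sigma$ define $\sigma_x$ by $e^{-\sigma_x}=e^{-\sigma}-\theta^\infty_x(t_j)$, so that $0\leq\sigma_x-\sigma\leq2e^{-\sigma}$. In terms of the quantities with horizon $t_j$,
\[
\widehat T_x^\infty(\sigma)=\widehat T_x(\sigma_x),\qquad y_x^\infty(\sigma)=e^{\sigma_x-\sigma}y_x(\sigma_x).
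\]
Lemma~\ref{lem:sync}(a) gives $U_x^\infty(\sigma)=U_x(\sigma_x)+O(e^{-\sigma})$. By~\eqref{eq:tj}, Lemma~\ref{lem:sync}(b) applies at every vertex. Hence
\begin{equation}\label{eq:syncinf}
y^\infty_x(\sigma)\leq2Y,\qquad|y^\infty_x(\sigma)-e^{U^\infty_x(\sigma)-\sigma}|\leq Ce^{-\sigma/16}\qquad(x\in F_\sigma).
\end{equation}

\textit{Third step: a gradient flow of bounded mass.} Set $p(\sigma)=e^{-\sigma}(e^{U^\infty(\sigma)}-W)$. This vector is nonnegative and supported in $F_\sigma$. By~\eqref{eq:syncinf}, $p\leq C$ and $\|y^\infty-p\|_1\leq C\sigma e^{-\sigma/16}$. Therefore
\[
p'-p(Ap-1)=p\,A(y^\infty-p)+e^{-\sigma}W\,Ay^\infty
\]
has $\ell^1$ norm at most $e^{-\sigma/20}$.

At most $2b(t_j)/\sigma\leq C$ vertices of $F_\sigma$ have $u_x(t_j)\geq\sigma/2$, and all the others have $p_x\leq e^{-\sigma/2}$. Thus $\|p\|_1\leq C$. Lemma~\ref{lem:length} now shows that the set
\[
V^*=\Big\{x:\sup_{\sigma\geq\sigma_1}(Ap)_x>\tfrac14\Big\}
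\]
has at most $C$ elements.

\textit{Fourth step: conclusion.} By~\eqref{eq:remain}, $\widehat T^\infty(\sigma_1)$ vanishes at vertices not visited by time $t_0$. Let $x\notin V^*\cup F(t_0)$. Then $U_x^\infty(\sigma_1)=w_x$, and $(Ay^\infty)_x\leq\frac12$ on $[\sigma_1,\infty)$. So $U_x^\infty(\sigma)\leq w_x+\sigma/2$, and~\eqref{eq:syncinf} gives $y_x^\infty(\sigma)\leq Ce^{-\sigma/16}\one_{\{x\in F_\sigma\}}$. It follows that
\[
\sum_{x\notin V^*\cup F(t_0)}T_x(\zeta)\leq\int_{\sigma_1}^\infty C\sigma e^{-\sigma/16}\,d\sigma\leq1.
\]
Thus a vertex $v$ with $u_v(t)-w_v>1$ must be adjacent to $V^*\cup F(t_0)$. By (R1) and (R3), there are at least $c_0K(t)$ such vertices at every time $t\geq t_0$. Hence $c_0K(t)\leq\Delta(C+K_0+\Delta)$, as required.
\end{proof}

\section{Proofs of the lemmas}\label{sec:proofs}

\subsection{Times are regular}
Here we prove Lemma~\ref{lem:reg}. Let $\rho=2\Delta+2$.

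\begin{center}
\textit{Our first goal} is a uniform trapping estimate.
\end{center}
We claim that if $X_n=v$ and $Z_n\leq a_++1$ on $B(v,\rho+1)$, then with conditional probability at least $c$ the walk never again leaves $B(v,\rho)$.

For $r\geq1$, the largest size of a clique in $B(v,r)$ lies between $2$ and $\Delta+1$. So for some $r\leq2\Delta-1$ it has the same value $k$ for $B(v,r)$ and $B(v,r+2)$. Take a $k$-clique in $B(v,r)$, and a maximal set $S$ that contains it and induces a complete $k$-partite graph. Then $S\cup\partial S\subset B(v,r+2)$. A vertex of $\partial S$ has no neighbour in some part, for otherwise it would lie in a $(k+1)$-clique. By maximality it is not adjacent to all of the remaining parts.

Apply Theorem~\ref{thm:trap} to the graph $H$ induced by $B(v,\rho)$. It shows that, with positive probability, the VRRW on $H$ makes a finite number $\mc N$ of visits to vertices at distance $\rho$ from $v$. At each such visit the walk on $G$ stays in $H$ with probability at least $q=a_-/(a_-+\Delta(a_++1))$. Given that it stays, it moves like the walk on $H$. So it stays forever with probability at least $\bb E_H[q^{\mc N}]>0$. By Section~\ref{sec:cont} this expectation is continuous in the initial weights, which range over a compact set. There are finitely many rooted graphs $H$ up to isomorphism, and the claim follows.

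\begin{center}
\textit{Our second goal} is to show that many vertices are heavy.
\end{center}
Call a discrete time $i$ an \emph{entrance} if, for some $v$ at distance $\rho+1$ from $X_i$, the walk visits $B(v,\rho+1)$ for the first time at time $i$. Call the entrance \emph{$n$-light} if $\sum_{x\sim X_i}Z_i(x)\leq\sqrt n$.

After an $n$-light entrance the walk follows a given geodesic to $v$ with probability at least $c/\sqrt n$, because only the first step involves weights outside $B(v,\rho+1)$. By the claim, it then stays in $B(v,\rho)$ with probability at least $c$. In that case there are at most $C$ further entrances, since every entrance is a first visit. By the Markov property of $(X_i,Z_i)$, the probability that there are ever $n/2$ or more $n$-light entrances is at most $Ce^{-c\sqrt n}$.

Every visited vertex $v\notin B(o,\rho+1)$ produces an entrance no later than its first visit, and each entrance is produced by at most $C$ vertices. So if $K=K(t)$ is large, at least $n=\lceil cK\rceil$ entrances have occurred by time $t$. Suppose that fewer than $n/2$ entrances are $n$-light. Then at least $n/(2\Delta)$ vertices $x\in F(t)$ satisfy $a_x+I_x(t)>\sqrt n/\Delta$. If (R2) holds, these vertices have $z_x(t)\geq K^{1/3}$, which is (R3).

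\begin{center}
\textit{Our third goal} is to verify (R1) and (R2).
\end{center}
List the vertices in order of discovery, breaking ties in a fixed way, and reveal $W_x$ when $x$ is discovered. At that moment $W_x$ still has its Gamma law. The variables $|w_x|$ and $W_x$ have uniformly exponential tails. So for a suitable $C_0$, (R1) fails for the first $K$ vertices with probability at most $CKe^{-cK^\gamma}$.

If $O$ is a counting process with continuous compensator $\Lambda$, then $\exp(sO-(e^s-1)\Lambda)$ is a supermartingale. Taking $s=\pm\frac12$ shows that $|O-\Lambda|$ ever exceeds $\Lambda/2+\lambda$ with probability at most $2e^{-\lambda/2}$. We apply this to $I_x$ and $O_x$ from the discovery of $x$ onwards. Summing all these error probabilities over $K\geq K_0$ proves the lemma. \qed

\subsection{Synchronization of the clocks}
Here we prove Lemma~\ref{lem:sync}. There is nothing to prove in (a) for an unvisited vertex, and all neighbours of a visited vertex lie in $F$. We have $|I_x-O_x|\leq1$ and $O_x\leq\sum_{v\sim x}I_v$. So (R1) and (R2) give, on $[0,t]$,
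\[
z_x\leq3\Lambda_x+C\lambda,\qquad\Lambda_x\leq3\min\{z_x,N_x\}+C\lambda.
\]
Once $\Lambda_x$ exceeds a large multiple of $\lambda$, we thus have $z_x\leq4\Lambda_x$ and $z_x,N_x\geq\Lambda_x/6$. From then on
\[
\theta_x(r)=\int_r^t\frac{d\Lambda_x}{z_xN_x}\leq\frac{36}{\Lambda_x(r)}.
\]
Before that, $z_x,\Lambda_x\leq C\lambda$ and $z_x,N_x\geq e^{-\lambda}$. Consequently, for a constant $Y$,
\begin{equation}\label{eq:apriori}
\theta_x(0)\leq C\lambda e^{2\lambda},\qquad\text{and}\qquad\max\{z_x,\Lambda_x\}\,\theta_x\leq Y\ \text{ whenever }\theta_x\leq1/\lambda.
\end{equation}
This gives $y_x(\sigma)\leq Y$. For $v\sim x$ we have $N_x\geq W_ve^{T_x}$, and hence $\Lambda_x\geq W_v(e^{T_x}-1)$. With~\eqref{eq:apriori}, this completes the proof of (a). We also obtain, for $0<\theta'<\theta''\leq1/\lambda$,
\begin{equation}\label{eq:lip}
\int_0^t\one_{\{\theta'\leq\theta_x\leq\theta''\}}\,dT_x\leq Y\log(\theta''/\theta').
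\end{equation}

For (b) write $\theta=e^{-\sigma}$.

\textit{Claim:} let $e=\{x,v\}$ satisfy $\mc S_e\leq\theta^{-1/8}$. If $z_x(r)\geq\theta^{-3/4}$ and $\theta_x(r)\leq\theta$, then
\[
\int_r^t\one_{\{\theta_v>\theta\}}\,dT_v\leq C\theta^{1/8}.
\]
Put $\epsilon=\theta^{1/8}$. By~\eqref{eq:lip}, the times with $\theta_v\leq(1+\epsilon)\theta$ contribute at most $Y\epsilon$. Let $\mc J$ be the set of times after $r$ with $\theta_v>(1+\epsilon)\theta$. Since $h_x\leq z_x(t)^{-2}\leq\theta^{3/2}$, we have $\varphi_x^2\leq(1+\epsilon/2)\theta$ on $\mc J$. So $\varphi_v-\varphi_x\geq c\epsilon\sqrt{\theta_v}$ there. The definition of $\mc S_e$ and~\eqref{eq:apriori} give
\[
\int_{\mc J}z_v\theta_v\,dT_v\leq C\theta^{3/4}\epsilon^{-2}\mc S_e\leq C\theta^{3/8},\qquad
\int_{\mc J}\frac{dT_v}{z_v\theta_v}\leq\log^+\frac{\theta_v(0)}\theta\leq\theta^{-1/8}.
\]
The claim follows from the Cauchy--Schwarz inequality.

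\textit{Upper bound on $U_x$.} Let $r$ be the first time with $\theta_x(r)\leq\theta$. Either $\theta z_x(r)=y_x(\sigma)$, or $r=0$ and $z_x(r)=W_x\leq\theta^{-3/4}$. Let $r^*$ be the first time in $[r,t]$ with $z_x\geq\theta^{-3/4}$, and let $r^*=t$ if there is none. By the claim,
\[
U_x(\sigma)\leq u_x(r^*)+\sum_{v\sim x}\int_{r^*}^t\one_{\{\theta_v>\theta\}}\,dT_v\leq u_x(r^*)+C\theta^{1/8}.
\]
Since $\theta z_x(r^*)\leq\max\{y_x(\sigma),\theta^{1/4}\}$, we get $\theta e^{U_x(\sigma)}\leq y_x(\sigma)+C\theta^{1/8}$.

\textit{Lower bound on $U_x$.} We may assume that $y_x(\sigma)\geq\theta^{1/16}$. Then $\theta_x(r)=\theta$ and $z_x(r)\geq\theta^{-15/16}$. We have
\[
U_x(\sigma)\geq u_x(r)-\sum_{v\sim x}J_v,\qquad J_v=\int_0^r\one_{\{\theta_v\leq\theta\}}\,dT_v.
\]
If $\theta_v(r)\geq\theta$, then $J_v=0$. If $z_v(r)\leq2\theta^{-3/4}$, then $J_v\leq z_v(r)\theta\leq2\theta^{1/4}$. In the remaining case put $\theta'=\max\{\theta_v(r),\theta/2\}$. Apply the claim with $x$ and $v$ exchanged and with $\theta'$ in place of $\theta$. It gives
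\[
z_x(r)(\theta-\theta')\leq\int_r^t\one_{\{\theta_x>\theta'\}}\,dT_x\leq C\theta^{1/8}.
\]
So $\theta-\theta'\leq C\theta^{17/16}$, which forces $\theta'=\theta_v(r)$. Then $J_v\leq C\theta^{1/16}$ by~\eqref{eq:lip}. In all cases $\theta e^{U_x(\sigma)}\geq y_x(\sigma)-C\theta^{1/16}$. \qed

\subsection{Estimating the Radon--Nikodym derivative}
This subsection and the next prepare the proof of Lemma~\ref{lem:clock}.

\begin{lemma}\label{lem:rev}
Fix $F$ with $|F|=K$. Let $\mc A$ be a Borel set of pairs, each consisting of $w\in\bb R^F$ and a regular history with discovered set $F$ and duration $t\leq t_*$. Assume that on $\mc A$ we have $u(t)\in\mc U$ and $\mc S(t)\geq\mc S_*$. Then the expected clock time during which the process is in $\mc A$ is at most
\[
C^K\,t_*\Vol(\mc U)\,\min\big\{1,e^{C(K+t_*)-\mc S_*}\big\}.
\]
\end{lemma}

\begin{proof}
Let $\pi$ be the density of $(w_x)_{x\in F}$. By (R1), $\pi(w)/W_o\leq C^K$ on $\mc A$. The clock runs at speed $1/\mathsf z_n$, and $\mathsf z_0=W_o$. So by~\eqref{eq:density} the expectation equals
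\begin{equation}\label{eq:rev}
\sum_{n\geq0}\sum_{x_1,\dots,x_n}\int_{\mc A}\frac{\pi(w)}{W_o}\,\Big[\mathsf z_0\cdots\mathsf z_{n-1}\,e^{-\sum_{x\in F}(z_x(t)-W_x)}\Big]\,dw\,dr_0\cdots dr_n.
\end{equation}
For a fixed history, $u=u(t)$ is a translate of $w$. We may therefore integrate over $u\in\mc U$ instead of $w$.

Define the \emph{reversed process} on $F$, started from $(x_n,u)$, as follows. It jumps to a neighbour $v$ at rate $z_v$, and the logarithmic weights of the neighbours of its position \emph{decrease} at unit speed. The bracket in~\eqref{eq:rev} is the density, under this process, of the history read backwards. For fixed $(x_n,u)$, its total mass over all histories of duration at most $t_*$ is at most $t_*$. This proves the bound $C^Kt_*\Vol(\mc U)$.

For the reversed process, $h$ is a function of the initial state and $\theta_x$ is the elapsed clock at $x$. So $\varphi$ is adapted, and we may define a second process by multiplying the rate of the jump from $x$ to $v$ by $\varphi_v/\varphi_x$. Its density with respect to the reversed process is $L=L_1L_2$, where we keep the forward time variable and
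\[
L_1=\frac{\varphi_o(0)}{\varphi_{x_n}(t)}\prod_{x\in F}\frac{\varphi_x(t)}{\varphi_x(0)},\qquad
\log L_2=-\sum_x\sum_{v\sim x}\int_0^tz_v\Big(\frac{\varphi_v}{\varphi_x}-1\Big)dT_x.
\]
Here $L_1$ is the telescoped product of the ratios $\varphi_v/\varphi_x$ over the jumps.

We have $\varphi_x(t)^2=h_x\leq1$ and $\theta_x(0)\leq T_x(t)/W_x$. Since $\sum_xu_x(t)^+\leq C_0K+\Delta t$, it follows that $\log L_1\geq-C(K+t)$.

For $e=\{x,v\}$ write $k_e=z_xz_v$ and $g_e=(\varphi_x-\varphi_v)^2$. Using $dT_x=-2z_x\varphi_x\,d\varphi_x$ and integrating by parts,
\[
\log L_2=-\sum_e\int_0^tk_e\,dg_e\geq\sum_e\Big(\int_0^tg_e\,dk_e-k_e(t)g_e(t)\Big)\geq\mc S(t)-\Delta K.
\]
The last step uses $dk_e\geq k_e(dT_x+dT_v)$ and $k_e(t)g_e(t)\leq k_e(t)(h_x+h_v)\leq2$.

Thus $L\geq e^{\mc S_*-C(K+t_*)}$ on $\mc A$. The bracket in~\eqref{eq:rev} multiplied by $L$ also has total mass at most $t_*$, and the second bound follows.
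\end{proof}

\subsection{The volume of the set of end points}
Fix a nondecreasing $C^2$ function $f$ such that $f,f',f''$ are bounded and $f(s)=e^s$ for $s\leq\log(2Y)$. Let $F\subset V$ with $|F|=K$.

\begin{definition}
An \emph{approximate solution} on $[\sigma_0,\infty)$ is a Lipschitz function $U$ with values in $\bb R^F$ and with a limit $U(\infty)$, such that $U'=Ay$ for a measurable $y$ with values in $[0,Y]^F$, and
\[
\|y-f(U-\sigma)\|+\|y-f'(U-\sigma)\|\leq e^{-\sigma/20},\qquad\|U\|\leq e^{\sigma/100}
\]
for all $\sigma\geq\sigma_0$.
\end{definition}

\begin{lemma}\label{lem:vol}
There is a constant $\delta\in(0,1)$ such that the following holds for large $\sigma_0$, all unit cubes $\mc Q,\mc Q'\subset\bb R^F$ and all $m\geq0$. Let $\mc U\subset\mc Q'$ be measurable. Assume that every point of $\mc U$ is the limit $U(\infty)$ of an approximate solution with
\[
U(\sigma_0)\in\mc Q,\qquad\int_{\sigma_0}^{(1+\delta)\sigma_0}\sum_xy_x\,d\sigma\geq m.
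\]
Then $\Vol(\mc U)\leq C^Ke^{-cm}$.
\end{lemma}

\begin{proof}
Let $\mc H_+$ and $\mc H_-$ be the spans of the eigenvectors of $A$ with positive and negative eigenvalues. Put $\mc H=\mc H_+\oplus\mc H_-$ and $n=\dim\mc H_-$. Let $R=|A|^{1/2}$ and $\Sigma=\operatorname{sign}A$, so that $A=R\Sigma R$. Let $d_-$ be the determinant of $R$ on $\mc H_-$. On $\mc H$ define
\[
Q(\xi)=\langle\xi,\Sigma\xi\rangle=\|\xi_+\|^2-\|\xi_-\|^2.
\]
We use the parameters
\[
\ell=\delta\sigma_0,\qquad\bar\sigma=\sigma_0+\ell,\qquad\eta=e^{-\sigma_0/60},\qquad\kappa=\Delta\sup f',\qquad r=\eta e^{\kappa\ell}.
\]
We take $\delta$ so small that each of the finitely many expressions $e^{C\ell}\eta$ below is at most one.

The projection of $\mc Q'$ on $\mc H_-^\perp$ has measure at most $C^K$. By Fubini's theorem it is enough to bound the $n$-dimensional measure of each fibre $\mc U\cap(u^*+\mc H_-)$ by $C^Ke^{-cm}$. A solution that ends in this fibre can be written as $U=u^*+R\xi$, with $\xi(\sigma)\in\mc H$, $\xi'=\Sigma Ry$ and $\xi(\infty)\in\mc H_-$. Choose a maximal family of such solutions whose end points $\xi^i(\infty)$ are at mutual distance at least $2\eta$, and let $M$ be its cardinality. The fibre has measure at most $C^Kd_-\eta^nM$. So it suffices to prove that
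\begin{equation}\label{eq:M}
M\leq C^Kd_-^{-1}\eta^{-n}e^{-cm}.
\end{equation}

\textit{First step: monotonicity.} Since $f$ is nondecreasing,
\[
\frac{d}{d\sigma}Q(\xi^i-\xi^j)=2\langle U^i-U^j,y^i-y^j\rangle\geq-8e^{\sigma/100}e^{-\sigma/20}.
\]
The integral of the right-hand side over $[\sigma_0,\infty)$ is at least $-\eta^2$. Therefore
\begin{equation}\label{eq:neg}
Q(\xi^i(\sigma)-\xi^j(\sigma))\leq-3\eta^2\qquad\text{for }i\neq j\text{ and }\sigma\geq\sigma_0.
\end{equation}

\textit{Second step: division into cells.} The points $R\xi^i_-(\sigma_0)$ lie in a ball of radius one in $\mc H_-$, and $\|R\|\leq\sqrt\Delta$. Comparing volumes, a maximal $r$-separated subset of the points $\xi^i_-(\sigma_0)$ has at most $C^Kd_-^{-1}r^{-n}$ elements. So this many balls of radius $r$ cover all these points.

For two solutions in the same ball, \eqref{eq:neg} gives $\|\xi^i(\sigma_0)-\xi^j(\sigma_0)\|\leq3r$, and hence $\|U^i(\sigma_0)-U^j(\sigma_0)\|\leq Cr$. By Section~\ref{sec:vol}, we can split the solutions in each ball into at most $C^K$ \emph{cells}, such that within a cell the points $U^i(\sigma_0)$ lie in one cube of side $r$. To obtain~\eqref{eq:M}, it remains to show that each cell contains at most $C^K(r/\eta)^ne^{-cm}$ solutions.

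\textit{Third step: linearization in a cell.} Let $\widetilde U^i=u^*+R\tilde\xi^i$ solve the exact equation $\tilde\xi'=\Sigma Rf(\widetilde U-\sigma)$ with $\tilde\xi^i(\sigma_0)=\xi^i(\sigma_0)$. Let $1$ be an index of the cell. By Gronwall's lemma, on $[\sigma_0,\bar\sigma]$,
\[
\|\xi^i-\tilde\xi^i\|\leq e^{C\ell}\eta^3,\qquad\max_x|\widetilde U^i_x-\widetilde U^1_x|\leq e^{C\ell}r.
\]
Let $D(\sigma)$ be the diagonal matrix with entries $D_x=f'(\widetilde U^1_x-\sigma)$. Let $J(\sigma)$ solve $J'=\Sigma RDR\,J$ on $\mc H$, with $J(\sigma_0)$ the identity. Then $\|J^{\pm1}\|\leq e^{\kappa\ell}$. Moreover $\det J=1$, because $\tr(\Sigma RDR)=\tr(DA)=0$.

Write $\bar J=J(\bar\sigma)$. Since $f''$ is bounded, a Taylor expansion gives
\[
\big\|\xi^i(\bar\sigma)-\xi^j(\bar\sigma)-\bar J(\xi^i(\sigma_0)-\xi^j(\sigma_0))\big\|\leq e^{C\ell}\eta^2.
\]
The vector $\bar J(\xi^i(\sigma_0)-\xi^j(\sigma_0))$ has norm at most $e^{C\ell}\eta$. So replacing $\xi^i(\bar\sigma)-\xi^j(\bar\sigma)$ by it changes $Q$ by at most $e^{C\ell}\eta^3\leq\eta^2$. By~\eqref{eq:neg},
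\begin{equation}\label{eq:lin}
Q\big(\bar J(\xi^i(\sigma_0)-\xi^j(\sigma_0))\big)\leq-2\eta^2\qquad(i\neq j).
\end{equation}

For every $\xi\in\mc H$ we have
\begin{equation}\label{eq:QJ}
\frac d{d\sigma}Q(J\xi)=2\langle RJ\xi,DRJ\xi\rangle\geq0.
\end{equation}
Hence $Q\circ J$ is positive definite on $\mc H_+$. Let $\Gamma(\sigma)$ be its determinant there, so that $\Gamma(\sigma_0)=1$. On $\mc H_-$ define
\[
q(\xi)=\max_{a\in\mc H_+}\big(-Q(\bar J(\xi+a))\big).
\]
This quadratic form is minus the Schur complement of the $\mc H_+$ block of $Q\circ\bar J$. Since $|\det(Q\circ\bar J)|=1$, we get $|\det q|=1/\Gamma(\bar\sigma)$.

The space $\bar J\mc H_+$ is complementary to $\mc H_-$, so we can choose $a$ with $\bar J(\xi+a)\in\mc H_-$. This shows that $q(\xi)\geq e^{-2\kappa\ell}\|\xi\|^2$.

Consider the ellipsoids $\{\xi\in\mc H_-:q(\xi-\xi^i_-(\sigma_0))<\eta^2/2\}$. They are disjoint by~\eqref{eq:lin}. They lie in a common ball of radius $2r$, and each has measure at least $(\eta/2)^n\,\Gamma(\bar\sigma)^{1/2}$. So the cell contains at most $C^K(r/\eta)^n\,\Gamma(\bar\sigma)^{-1/2}$ solutions.

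\textit{Fourth step: growth of $\Gamma$.} We finish by showing that $\log\Gamma(\bar\sigma)\geq cm-CK$. Fix $\sigma$, and consider the bilinear form $\xi\cdot\Sigma\xi'$. Choose a basis $(e_i)$ of $J\mc H_+$ and a basis $(e_j')$ of its orthogonal complement for this form, in which the form is diagonal with entries $+1$ and $-1$ respectively. Then $\sum_ie_ie_i^\top-\sum_je_j'e_j'^\top=\Sigma$. Multiplying on the left by $D^{1/2}R$ and on the right by its transpose gives
\[
P-P'=\widetilde A:=D^{1/2}AD^{1/2},\qquad P=\sum_i(D^{1/2}Re_i)(D^{1/2}Re_i)^\top,
\]
where $P'$ is defined in the same way from the $e_j'$. Both $P$ and $P'$ are positive semidefinite, and $\tr P=\tr P'$ because $\tr\widetilde A=0$. By~\eqref{eq:QJ},
\[
(\log\Gamma)'=2\tr P=\tr P+\tr P'\geq\tr|\widetilde A|\geq\frac{\tr\widetilde A^2}{\kappa}=\frac1\kappa\sum_x\sum_{v\sim x}D_xD_v.
\]

Put $d=f'(U^1-\sigma)$. Then $\frac d{d\sigma}f(U^1-\sigma)=d\,(Ay^1-1)$. Since $f$ is bounded,
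\[
\int_{\sigma_0}^{\bar\sigma}d\cdot Ay^1\,d\sigma\geq\int_{\sigma_0}^{\bar\sigma}\sum_xd_x\,d\sigma-CK.
\]
The bounded vectors $d$, $y^1$ and $(D_x)_x$ are within distance $e^{C\ell}\eta^3$ of each other, and $\ell e^{C\ell}\eta^3\leq1$. Hence
\[
\int_{\sigma_0}^{\bar\sigma}\sum_x\sum_{v\sim x}D_xD_v\,d\sigma\geq m-CK,
\]
which gives the required bound on $\Gamma(\bar\sigma)$.
\end{proof}

\subsection{The clock time is small}
Here we prove Lemma~\ref{lem:clock}. Let $t$ be regular with $K=K(t)$ large. Write $b=b(t)$ and $\beta=b/K$, and let $s$ attain the maximum in the definition of $b$. Then $\beta\geq c\log K$ and $\beta\leq s\leq b$.

\textit{First step: the size of the configuration.} We have $\nu(s')\leq b/s'$ for $s'\geq\frac13\log K$. Also $\psi\leq b$ and $\log b=\log K+\log\beta\leq C\beta$. So
\[
\sum_{x\in F}u_x(t)^+\leq K\log K+b\log b\leq CK\beta^2.
\]
Since $w\leq U(\sigma)\leq u(t)$ and $t\leq\sum_{x\in F}(u_x(t)-w_x)$, (R1) gives
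\begin{equation}\label{eq:size}
t\leq CK\beta^2,\qquad\sum_{x\in F}|U_x(\sigma)|\leq CK\beta^2\quad\text{for all }\sigma\leq\infty.
\end{equation}
In particular, $u(t)$ and every $U(\sigma)$ lie in a fixed family of at most $(C\beta^2)^K$ unit cubes.

\textit{Second step: an active window.} For $\sigma\geq s/(8\Delta)$ we have $\sigma\geq\log K/(24\Delta)$. So $\lambda\leq e^{\sigma/200}$ by the choice of $\gamma$, and Lemma~\ref{lem:sync} applies.

Let $F'$ be the set of vertices $v\in F$ with $u_v(t)\geq s$ that have no neighbour $x\in F$ with $u_x(t)\geq2\Delta s$. By the choice of $s$ we have $\nu(2\Delta s)\leq\nu(s)/(2\Delta)$. Hence $|F'|\geq\nu(s)/2$, that is, $s|F'|\geq b/2$.

For every $x$ we have $T_x(t)-\widehat T_x(\sigma)\leq z_x(t)e^{-\sigma}$. So for $v\in F'$,
\[
U_v(2\Delta s)\geq s-\Delta,\qquad\text{while}\qquad U_v\big(\tfrac s{4\Delta}\big)\leq\tfrac s4+C+(\Delta+1)|w_v|
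\]
by Lemma~\ref{lem:sync}(a). Summing over $F'$ and using (R1), we obtain
\[
\Delta\int_{s/(4\Delta)}^{2\Delta s}\sum_xy_x\,d\sigma\geq\tfrac34s|F'|-CK\geq\tfrac b4.
\]
Thus there is a $\sigma_0$ of the form $(1+\delta)^i$, with $s/(8\Delta)\leq\sigma_0\leq2\Delta b$, such that
\begin{equation}\label{eq:active}
\int_{\sigma_0}^{(1+\delta)\sigma_0}\sum_xy_x\,d\sigma\geq cb.
\end{equation}

\textit{Third step: summation.} Fix $K$, $k$ and the discovered set $F$, and consider the regular times with $b\in[k,k+1)$. Up to a factor of two, $\beta$ is now the fixed number $k/K$. Since $\beta\geq c\log K$, any factor $(C\beta)^{CK}$ is $e^{o(k)}$ as $K\to\infty$, uniformly in $k$.

\textit{First case:} $\mc S(t)>C_1K\beta^2$. By~\eqref{eq:size} and Lemma~\ref{lem:rev}, if $C_1$ is a large enough constant, these times have expected clock time at most $e^{o(k)-k^2/K}\leq e^{-4k}$.

\textit{Second case:} $\mc S(t)\leq C_1K\beta^2$. We check that $U$ is an approximate solution on $[\sigma_0,\infty)$. Let $\sigma\geq\sigma_0$, so that $\beta\leq8\Delta\sigma$. Lemma~\ref{lem:sync}(a) gives $y\leq Y$ and $|U_x|\leq C(\lambda+\sigma)\leq e^{\sigma/100}$.

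At most $2\mc S(t)e^{-\sigma/8}\leq CK\sigma^2e^{-\sigma/8}$ vertices violate the hypothesis of Lemma~\ref{lem:sync}(b). At all other vertices $e^{U_x-\sigma}\leq2Y$, so there both $f(U_x-\sigma)$ and $f'(U_x-\sigma)$ equal $e^{U_x-\sigma}$. Hence
\[
\|y-f(U-\sigma)\|+\|y-f'(U-\sigma)\|\leq C\sigma e^{-\sigma/16}\leq e^{-\sigma/20}.
\]

There are at most $C\log k$ choices of $\sigma_0$, and at most $(C\beta^2)^{2K}$ choices of the cubes that contain $U(\sigma_0)$ and $u(t)$. For each choice, the set of possible values of $u(t)$ is a Borel image of a Borel set, hence Lebesgue measurable. By~\eqref{eq:active} and Lemma~\ref{lem:vol}, the union of these sets has volume at most $e^{o(k)-ck}$. By Lemma~\ref{lem:rev}, the expected clock time in this case is at most $e^{o(k)-ck}$.

Finally we sum over the at most $\Delta^{2K}$ connected sets $F\ni o$, and over the $K\geq K_1$ with $cK\log K\leq k+1$. This costs another factor $e^{o(k)}$, and the lemma follows if $K_1$ is large. \qed

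\appendix

\section{Proof of Lemma~\ref{lem:length}}\label{sec:length}

In this appendix constants depend on $m$ and $\Delta$. For a finitely supported $p\geq0$ define
\[
\mc E(p)=\sum_xp_x-\tfrac12\,p\cdot Ap,\qquad g(p)^2=\sum_xp_x\big(1-(Ap)_x\big)^2.
\]

\begin{center}
\textit{A gradient inequality that is uniform in the graph.}
\end{center}
We claim that there are a finite set $\mc C\subset\bb R$ and an exponent $\alpha\in(0,1/2]$, depending only on $m$ and $\Delta$, such that
\begin{equation}\label{eq:loj}
\operatorname{dist}(\mc E(p),\mc C)^{1-\alpha}\leq Cg(p)\qquad\text{whenever }\|p\|_1\leq m.
\end{equation}

On a fixed finite graph, the polynomial $P(q)=\mc E(q^2)$ satisfies $|\nabla P(q)|=2g(q^2)$. Cover the compact set $\{\sum_xq_x^2\leq m\}$ by finitely many of the neighbourhoods from Theorem~\ref{thm:loj}, and let $\mc C$ contain the values of $P$ at their centres. This proves~\eqref{eq:loj} for that graph. We may therefore choose $\mc C\ni0$, $\alpha$ and $C$ that work for all graphs with at most $2\Delta m$ vertices.

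Now consider a general graph. Since $\mc E$ is bounded, we may assume that $g(p)\leq1$. The set $S=\{x:(Ap)_x\geq\frac12\}$ has at most $2\Delta m$ elements, and the mass of $p$ outside $S$ is at most $4g(p)^2$. So $\bar p=p\one_S$ satisfies
\[
|\mc E(p)-\mc E(\bar p)|\leq Cg(p)^2,\qquad g(\bar p)\leq Cg(p).
\]
Apply~\eqref{eq:loj} to $\bar p$ on the graph induced by $S$. Since $2(1-\alpha)\geq1$, we obtain~\eqref{eq:loj} for $p$.

\begin{center}
\textit{The length of the trajectory.}
\end{center}
Let $p(\sigma)$ be as in the lemma, and write $g=g(p(\sigma))$ and $\epsilon=e^{-\sigma/40}$. Then
\[
\frac d{d\sigma}\mc E(p)=(1-Ap)\cdot p'\leq-g^2+C\epsilon^2.
\]
For a large enough constant $C'$, the bounded function $e(\sigma)=\mc E(p(\sigma))+C'\epsilon^2$ therefore satisfies $e'\leq-(g^2+\epsilon^2)$. By~\eqref{eq:loj}, $\operatorname{dist}(e,\mc C)^{1-\alpha}\leq C(g+\epsilon)$. Hence, almost everywhere,
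\[
g+\epsilon\leq\frac{2(g^2+\epsilon^2)}{g+\epsilon}\leq\frac{C|e'|}{\operatorname{dist}(e,\mc C)^{1-\alpha}}.
\]
The function $e$ is strictly decreasing, and $\operatorname{dist}(\cdot,\mc C)^{\alpha-1}$ is locally integrable. So $\int_{\sigma_1}^\infty g\,d\sigma\leq C$. By the Cauchy--Schwarz inequality, $\|p'\|_1\leq\sqrt m\,g+\epsilon^2$. We conclude that
\[
\sum_x\sup_{\sigma\geq\sigma_1}p_x(\sigma)\leq m+\int_{\sigma_1}^\infty\|p'\|_1\,d\sigma\leq C.\qed
\]

\begin{thebibliography}{99}

\bibitem{B}
M.~Bena\"im.
\newblock Vertex-reinforced random walks and a conjecture of Pemantle.
\newblock {\em Ann. Probab.}, 25(1):361--392, 1997.

\bibitem{BT}
M.~Bena\"im and P.~Tarr\`es.
\newblock Dynamics of vertex-reinforced random walks.
\newblock {\em Ann. Probab.}, 39(6):2178--2223, 2011.

\bibitem{CT}
C.~Cotar and D.~Thacker.
\newblock Edge- and vertex-reinforced random walks with super-linear reinforcement on infinite graphs.
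\newblock {\em Ann. Probab.}, 45(4):2655--2706, 2017.

\bibitem{ER}
D.~Erhard and G.~Reis.
\newblock Stochastic processes with competing reinforcements.
\newblock arXiv:2105.00880, 2021.

\bibitem{GK}
Y.~Giga and R.~V. Kohn.
\newblock Characterizing blowup using similarity variables.
\newblock {\em Indiana Univ. Math. J.}, 36(1):1--40, 1987.

\bibitem{LV}
V.~Limic and S.~Volkov.
\newblock VRRW on complete-like graphs: almost sure behavior.
\newblock {\em Ann. Appl. Probab.}, 20(6):2346--2388, 2010.

\bibitem{L}
S.~\L ojasiewicz.
\newblock Une propri\'et\'e topologique des sous-ensembles analytiques r\'eels.
\newblock In {\em Les \'Equations aux D\'eriv\'ees Partielles}, pages 87--89. CNRS, Paris, 1963.

\bibitem{P}
R.~Pemantle.
\newblock Vertex-reinforced random walk.
\newblock {\em Probab. Theory Related Fields}, 92(1):117--136, 1992.

\bibitem{PV}
R.~Pemantle and S.~Volkov.
\newblock Vertex-reinforced random walk on $\bb Z$ has finite range.
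\newblock {\em Ann. Probab.}, 27(3):1368--1388, 1999.

\bibitem{QT}
S.~Qin and P.~Tarr\`es.
\newblock Continuous-time vertex-reinforced random walks on complete-like graphs.
\newblock arXiv:2311.13465, 2023.

\bibitem{ST}
C.~Sabot and P.~Tarr\`es.
\newblock Inverting Ray-Knight identity.
\newblock {\em Probab. Theory Related Fields}, 165:559--580, 2016.

\bibitem{T04}
P.~Tarr\`es.
\newblock Vertex-reinforced random walk on $\bb Z$ eventually gets stuck on five points.
\newblock {\em Ann. Probab.}, 32(3B):2650--2701, 2004.

\bibitem{T11}
P.~Tarr\`es.
\newblock Localization of reinforced random walks.
\newblock arXiv:1103.5536, 2011.

\bibitem{V}
S.~Volkov.
\newblock Vertex-reinforced random walk on arbitrary graphs.
\newblock {\em Ann. Probab.}, 29(1):66--91, 2001.

\bibitem{W}
M.~P. Wojtkowski.
\newblock Monotonicity, $\mc J$-algebra of Potapov and Lyapunov exponents.
\newblock In {\em Smooth Ergodic Theory and its Applications}, Proc. Sympos. Pure Math. 69, pages 499--521. Amer. Math. Soc., 2001.

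\end{thebibliography}

\end{document}
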